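\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\J{\mathcal J}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Closing geodesics beyond the $C^1$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a closed Riemannian surface, every geodesic can be closed by a $C^2$-small perturbation of the metric. In higher dimension, we prove this outside the interior of the set of orbits with a dominated splitting, and we close every geodesic in the $C^{1,s}$ topology for all $s<1$.
\end{abstract}

\section{Introduction}

The Closing Problem asks whether an orbit which almost returns to its starting point becomes periodic after a small change of the system. It was solved by Pugh \cite{pugh} for vector fields in the $C^1$ topology, and by Pugh and Robinson \cite{pr} for Hamiltonians in the $C^2$ topology. Both proofs use perturbations supported in a small region of the phase space. A change of a Riemannian metric near a point acts on all directions at that point, and the following question was left open in \cite[\S 10]{pr}.\\

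\noindent{\bf Closing Problem for Riemannian metrics.} Given a unit vector $(x,v)$ on a closed Riemannian manifold $(M,g)$, in which topologies is $g$ a limit of metrics whose geodesic with initial data $(x,v)$ is closed?\\

The first answer is due to Rifford \cite{rifford}, who also treats metrics of class $C^k$ with $k\geq3$.

\begin{theorem}[Closing Lemma for metrics in the $C^1$ topology]\label{THMrifford}
For any smooth $g$, a closed geodesic with a tangent vector arbitrarily near $(x,v)$ can be created by a conformal change of $g$ which is arbitrarily small in the $C^1$ topology.
\end{theorem}

Rifford conjectured that closing is possible in the $C^2$ topology, which is the $C^1$ topology for the geodesic flow. Since then, Bessa and Torres \cite{bt} have deduced from Theorem \ref{THMrifford} a density theorem for continuous geodesic flows. Irie \cite{irie} proved that the closed geodesics of a $C^\infty$-generic metric on a surface are dense in the surface, with no control on their directions. Chen \cite{chen} obtained a $C^\infty$ closing lemma on surfaces within the larger class of Finsler metrics, and Xue \cite{xue} studied typical perturbations of flat tori. To our knowledge, Theorem \ref{THMrifford} has remained the best result for a general Riemannian metric and a prescribed direction, even on surfaces; see the discussion by Contreras and Mazzucchelli in \cite[\S1.1]{cm}.

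We prove the conjecture for surfaces, and we improve the topology in every dimension. From now on, $M$ is a closed manifold of dimension $n\geq 2$ and $g$ is a smooth, that is $C^\infty$, metric. We write $\phi_t$ for the geodesic flow on the unit tangent bundle $U^gM$, which carries the Sasaki metric and its distance $d$. Let $E_\xi$ be the orthogonal complement of the flow direction at $\xi\in U^gM$, and let $P_t=P_t(\xi):E_\xi\to E_{\phi_t\xi}$ be the restriction of $d\phi_t$. For $A>0$ and $\lambda\in(0,1)$, we call $\xi$ {\it $(A,\lambda)$-dominated} if there is a nontrivial splitting $E_\xi=E^+\oplus E^-$ such that
\begin{equation}\label{dom}
\frac{|P_{s+t}Y^-|}{|P_sY^-|}\leq A\lambda^t\,\frac{|P_{s+t}Y^+|}{|P_sY^+|}\qquad\forall s\in\R,\ \forall t\geq0,\ \forall Y^\pm\in E^\pm\setminus\{0\}.
\end{equation}
We call $\xi$ {\it dominated} if this holds for some $A$ and $\lambda$.

\begin{theorem}\label{THM}
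There is a constant $C_g$ with the following property. For every $(x,v)\in U^gM$ and $\epsilon>0$, there are a smooth function $f:M\to\R$ with
$$
\|f\|_{C^1}<\epsilon,\qquad\|f\|_{C^2}\leq C_g,
$$
and a closed geodesic of $e^fg$ having a tangent vector at distance less than $\epsilon$ from $(x,v)$. Moreover, one can achieve $\|f\|_{C^2}<\epsilon$ in each of the following cases:
\begin{itemize}
\item[(a)] $n=2$;
\item[(b)] $n$ is arbitrary and $(x,v)$ is not an interior point of the set of dominated vectors.
\end{itemize}
\end{theorem}

The proof in \cite{rifford} closes a single near return and has no control on the number of geodesic arcs crossing the perturbation. We use many tiny jumps instead. Preservation of volume yields a periodic pseudo-orbit with jumps of size $\sigma$ and length much smaller than $\sigma^{-\alpha}$, for a fixed $\alpha<1$. If it is chosen minimal, a tube of width $\sigma$ around any of its arcs is crossed during only a small fraction of the time, and the metric can be changed between the crossings. The one obstacle which minimality does not remove is a nearby arc running in the opposite direction. We push it away, and this is where domination enters.

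\begin{corollary}\label{COR}
Let $(x,v)\in U^gM$ and $s\in(0,1)$. Then $g$ is a $C^{1,s}$ limit of smooth metrics whose geodesic with initial data $(x,v)$ is closed. In cases (a) and (b), it is a $C^2$ limit of such metrics.
\end{corollary}

Nondegenerate closed geodesics survive $C^2$-small perturbations, so we also obtain a general density theorem.

\begin{corollary}\label{CORgeneric}
On a closed surface, the metrics whose periodic orbits are dense in the unit tangent bundle form a residual subset of the space of $C^2$ metrics.
\end{corollary}

By Pesin's entropy formula, (b) holds at every vector when the Liouville measure has zero entropy. We do not prove the full conjecture. It remains open when $n\geq3$ and a whole neighborhood of $(x,v)$ is dominated, as happens for the partially hyperbolic flows of \cite{cap}.

Several ingredients come from earlier work. The interpolation between geodesics and the shape of the conformal factor follow \cite{rifford}. Cutting off a perturbation near crossing geodesics is familiar from Franks' lemma \cite{cp}. Lemma \ref{LEMloop} uses the discretization of Lax \cite{lax} and the ball growing method of Leighton and Rao \cite{lr}. Lemma \ref{LEMpugh} is a form of Pugh's algebraic lemma, which we prove with the normalization of Barthe \cite{barthe} and Forster \cite{forster}. Cutting a periodic pseudo-orbit at its close returns is also used in ergodic optimization \cite{contreras,hlmxz}. The alternative in Lemma \ref{LEMsteer} (ii) goes back to Selgrade \cite{selgrade}, and to Ma\~n\'e and Bochi--Viana \cite{bv}.\\

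\noindent Section \ref{Scurves} constructs an almost geodesic closed curve with few obstacles (Proposition \ref{PROP}). In Section \ref{Sproof} we turn it into a geodesic and deduce the results above. Four technical lemmas are proved in the appendix.\\

\noindent Notations: We set $D:=2n-2$ and $\alpha:=1-1/(100D)$. After rescaling $g$, its injectivity radius exceeds $10$. The letters $C,c$ denote positive constants which depend only on $g$ and may change from line to line. A vector $\xi$ is {\it recurrent} if $\phi_{k}\xi\to\xi$ along a sequence of integers $k\to+\infty$; such vectors are dense by Poincar\'e's theorem. A function on $U^gM$ is {\it even} if it is invariant under $\xi\mapsto-\xi$. On a circle $\R/T\Z$, the distance is written $|t-t'|$.

\section{Closed curves with few obstacles}\label{Scurves}

\subsection{Statement of the result}

Curves are of class $C^1$, piecewise smooth, and of unit speed. The curvature of $\gamma$ is $\kappa:=\nabla_t\dot\gamma$. For a $C^1$, piecewise smooth normal field $y$ along $\gamma$, we denote by $y'$ its normal covariant derivative and we set
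$$
Y:=(y,y'),\qquad\J y:=y''+\mathrm{Rm}(y,\dot\gamma)\dot\gamma.
$$
Along a geodesic, $Y(t)$ is an element of $E_{\dot\gamma(t)}$, and $\J y=0$ means $Y(t)=P_tY(0)$. We say that $y$ is {\it $a$-admissible} if $Y$ never vanishes and $|\J y|\leq a|Y|$. In that case $\log|Y|$ is $C(1+a)$-Lipschitz.

Set $\beta:=c\min\{a,1\}$ with $c\leq1/4$ small. Along any geodesic, the following holds.
\begin{itemize}
\item[($*$)] If $Y_0\neq0$ and $|Z|\leq\beta|Y_0|$, some $a$-admissible field on $[0,1]$ satisfies $Y(0)=Y_0$ and $Y(1)=P_1(Y_0+Z)$.
\end{itemize}
Indeed, it suffices to interpolate between the two Jacobi fields with a fixed cutoff function.

We call $\xi$ {\it $a$-steerable} if there is $\ell_0>0$ such that, for all nonzero $Y_0\in E_\xi$ and $Y_1\in E_{\phi_{\ell_0}\xi}$, some $a$-admissible field along the geodesic of $\xi$ goes from $Y(0)=Y_0$ to a positive multiple $Y(\ell_0)$ of $Y_1$. The next lemma is proved in Appendix \ref{Asteer}.

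\begin{lemma}\label{LEMsteer}
(i) There is $a_0=a_0(g)$ such that every vector is $a_0$-steerable.

\noindent(ii) For every $a>0$ there are $A>0$ and $\lambda\in(0,1)$ such that every recurrent vector is $a$-steerable or $(A,\lambda)$-dominated.
\end{lemma}

Given a closed curve $\gamma$, we measure the proximity of two of its points, regardless of orientation, by
$$
\Delta(t,t'):=\min\bigl\{d(\dot\gamma(t),\dot\gamma(t')),\ d(\dot\gamma(t),-\dot\gamma(t'))\bigr\}.
$$

\begin{proposition}\label{PROP}
There is $B=B(g)$ with the following property. Let $a\in(0,a_0]$, and let $\mathcal U\subset U^gM$ be an open set which contains a recurrent $a$-steerable vector $\xi_0$ and no periodic vector. For every $\delta>0$, there are a closed curve $\gamma:\R/T\Z\to M$ with a tangent vector within $\delta$ of $\mathcal U$, and a continuous function $r:\R/T\Z\to(0,\delta]$, such that:
\begin{itemize}
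\item[(S1)] $r(t')\leq Br(t)$ if $|t-t'|\leq1$;
\item[(S2)] $|\kappa|\leq Bar$;
\item[(S3)] $\Delta(t,t')\geq r(t)/B$ if $|t-t'|\geq2$;
\item[(S4)] for all $t$ and $R\geq1$, the set of $t'$ with $\Delta(t,t')\leq R\max\{r(t),r(t')\}$ is covered by at most $BR^\alpha$ unit intervals.
\end{itemize}
\end{proposition}

We fix $a,\mathcal U,\xi_0$ until the end of this section.

\subsection{Choosing a loop and spreading its jumps}

The following two lemmas are proved in Appendices \ref{Aloop} and \ref{Apugh}. On a hypersurface transverse to the flow, the {\it flux} is the measure obtained by contracting the Liouville volume with the geodesic vector field.

\begin{lemma}\label{LEMloop}
Let $\psi$ embed a cube $Q\subset\R^D$ in $U^gM$, transversally to the flow. Assume that the flux pulls back to the Lebesgue measure and that return times to $\psi(Q)$ are at least $1$. For every $\delta>0$ there are $x_i,y_i\in Q$ and $\tau_i\geq1$, indexed by a finite cyclic group, such that
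$$
\phi_{\tau_i}\psi(y_i)=\psi(x_{i+1})\quad\mbox{and}\quad\Bigl(\sum_i\tau_i\Bigr)\max_i|x_i-y_i|^\alpha\leq\delta.
$$
\end{lemma}

\begin{lemma}\label{LEMpugh}
Let $F_1,\ldots,F_N$ be linear isomorphisms from $\R^D$ to Euclidean spaces. There are a Euclidean norm $\|\cdot\|$ on $\R^D$, numbers $m_k>0$, and operators $A_k$ which are self-adjoint and positive for this norm, such that $\sum_kA_k=\mathrm{Id}$ and
$$
|F_kz|\geq m_k\|z\|,\qquad|F_kA_kz|\leq\frac DN\,m_k\|z\|\qquad\forall z\in\R^D,\ \forall k.
$$
\end{lemma}

Together they give a first closed curve.

\begin{lemma}\label{LEMcurve}
Let $\mathcal V\subset\mathcal U$ be an open neighborhood of $\xi_0$, $L\geq10$ and $\eta\in(0,1)$. There is an even Lipschitz function $w:U^gM\to[0,1]$ such that, for every $\delta>0$, there are $\sigma\in(0,\delta)$ and a smooth closed curve $\gamma$ of length $T\leq\delta\sigma^{-\alpha}$ with the following properties:
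\begin{itemize}
\item[(i)] $|\kappa|+|\kappa'|\leq\eta\sigma w(\dot\gamma)$;
\item[(ii)] there is a nonempty set of times, called visits, at mutual distance at least $L$, at which $\dot\gamma\in\pm\mathcal V$ and $w(\dot\gamma)>0$; moreover $w(\dot\gamma(t))=0$ if $t$ is at distance at least $4$ from all visits;
\item[(iii)] if $w(\xi)>0$ and $R>0$, the set of $t$ with $d(\dot\gamma(t),\xi)\leq R\sigma w(\xi)$ is covered by $\lceil(CR)^\alpha\rceil$ unit intervals.
\end{itemize}
\end{lemma}

Note that the constant in (iii) does not depend on $\eta$, and that a single interval suffices when $R\leq1/C$.

\begin{proof}
Step 1: The flow box. Let $N\geq C/\eta$ be a large integer. Choose times $t_1,\ldots,t_N$ with $t_1\geq2L$, $t_{k+1}\geq t_k+2L$ and $\phi_{t_k}\xi_0\in\mathcal V$. Let $\psi$ parametrize a hypersurface tangent to $E_{\xi_0}$ at $\psi(0)=\xi_0$, in coordinates where the flux is the Lebesgue measure. Apply Lemma \ref{LEMpugh} to $F_k:=P_{t_k}(\xi_0)\,d\psi(0)$ and set
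$$
\Psi(s,z):=\phi_s\psi(z),\quad\mathcal B:=\{\|z\|<r_0\},\quad\omega(z):=r_0-\|z\|,\quad\Sigma:=\psi(\mathcal B).
$$
The orbit of $\xi_0$ is injective, and no orbit of a geodesic flow meets its opposite. So for $r_0$ small, $\Psi$ embeds $[-2L,t_N+2L]\times2\mathcal B$ onto a box disjoint from its opposite, with $\Sigma\subset\mathcal U$ and $\Psi(t_k,\mathcal B)\subset\mathcal V$.

For $|s-t_k|\leq5$, the differential of the coordinate $z$ at $\phi_s\xi_0$ has norm at most $C/m_k$. Hence, for $r_0$ small, there is $\delta_0>0$ such that every $\xi'$ within $\delta_0$ of a point $\xi=\Psi(s,z)$, with $|s-t_k|\leq4$ and $z\in\mathcal B$, can be written $\xi'=\Psi(s',z')$ with
\begin{equation}\label{box1}
|s'-s|\leq1/4,\qquad\|z'-z\|\leq C\,d(\xi,\xi')/m_k.
\end{equation}
Likewise, whenever $z$ and $z+A_ke$ belong to $\mathcal B$,
\begin{equation}\label{box2}
d\bigl(\Psi(t_k,z),\Psi(t_k,z+A_ke)\bigr)\leq2Dm_k\|e\|/N.
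\end{equation}
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,2]$ and supported in $[-2,3]$. We define
$$
w\bigl(\pm\Psi(s,z)\bigr):=\omega(z)\sum_km_k\,\chi(s-t_k)
$$
at the points of the two boxes with $z\in\mathcal B$, and $w:=0$ elsewhere. For $r_0$ small, $w\leq1$.\\

\noindent Step 2: A minimal loop. An {\it arc} is an orbit segment which meets $\Sigma\cup-\Sigma$ exactly at its two ends. A {\it loop} is a cyclic sequence of arcs such that each arc ends in the disc, $\Sigma$ or $-\Sigma$, where the next one starts. Each such junction is a {\it passage}; it has a sign, an arrival point $x_i\in\mathcal B$ and a departure point $y_i\in\mathcal B$. The size of the loop is
$$
\sigma:=\max_i\frac{\|x_i-y_i\|}{\max\{\omega(x_i),\omega(y_i)\}},
$$
and its cost is $T_0\sigma^\alpha$, where $T_0\geq1$ is its total duration. We have $\sigma>0$ because $\mathcal U$ contains no periodic vector. Lemma \ref{LEMloop}, applied to a cube in $\frac12\mathcal B$, gives a loop of arbitrarily small cost. Among the finitely many loops formed with some of its arcs, each used at most once, we choose one of least cost. Its size is then arbitrarily small as well.

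If we select $p\geq2$ passages of the same sign, we can cut the loop there and close each of the $p$ pieces by a new jump. One of the new loops has duration at most $T_0/p$. By minimality,
\begin{equation}\label{cut}
\mbox{if all the new loops have size at most }S\sigma,\mbox{ then }p\leq S^\alpha.
\end{equation}

\noindent Step 3: The curve. Consider a positive passage from $x$ to $y$. Set $e:=y-x$ and $z_k:=x+(A_1+\cdots+A_k)e$. The partial sums of the $A_k$ lie between $0$ and $\mathrm{Id}$, so $z_k$ is within $\|e\|/2$ of $(x+y)/2$. We let $\dot\gamma$ follow $\Psi(\cdot,z_{k-1})$ until $s=t_k$, and $\Psi(\cdot,z_k)$ from $s=t_k+1$ on. In between, we interpolate the two geodesics in a chart with a fixed cutoff function, and we reparametrize by arc length. By (\ref{box2}), the interpolating curve is $Cm_k\|e\|/N$-close to a geodesic in $C^3$. By (\ref{box1}), the coordinate $z$ of $\dot\gamma$ satisfies
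\begin{equation}\label{mid}
\Bigl\|z-\frac{x+y}2\Bigr\|\leq\Bigl(\frac12+\frac CN\Bigr)\|e\|
\end{equation}
throughout the box. In particular $\omega(z)$ is constant there up to a factor $1+O(\sigma)$. For a negative passage, we use the reverse of the curve built from $y$ to $x$. Outside the boxes we follow the arcs of the loop.

This defines a closed curve of length $T\leq2T_0$. It satisfies (i) because $N\geq C/\eta$, and it satisfies (ii) with the times where $s=t_k$ as visits.\\

\noindent Step 4: Proof of (iii). By symmetry, let $\xi=\Psi(s,z)$ with $|s-t_k|\leq3$, so that $w(\xi)\leq m_k\omega(z)$. Fix a small $\delta_1>0$ which depends only on the box. If $R\sigma>\delta_1$, then $T\leq R^\alpha$ once the cost is small enough, and we are done.

Assume $R\sigma\leq\delta_1$. By (\ref{box1}), at each time under consideration the coordinate of $\dot\gamma$ is within $CR\sigma\omega(z)\leq\omega(z)/4$ of $z$. So this time belongs to the crossing of the box which follows some positive passage, and each passage accounts for one unit interval at most. Let $p$ be the number of passages involved, and suppose $p\geq2$. By (\ref{mid}), any two of them satisfy
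$$
\|x_i-y_j\|\leq(1+C/N)\bigl(\|x_i-y_i\|+\|x_j-y_j\|\bigr)+CR\sigma\omega(z).
$$
For $R\geq1$ we may take $S=CR$ in (\ref{cut}), so $p\leq(CR)^\alpha$. For $R\leq1$ we may take $S=2+C(1/N+R+\sigma)$. Since $2^\alpha<2$, this contradicts $p\geq2$ when $1/N$, $R$ and $\sigma$ are less than some $c$. These two facts give (iii).
\end{proof}

\subsection{Propagating the estimate along the curve}

We shall have to modify $\gamma$ where $w$ vanishes, so we extend Lemma \ref{LEMcurve} (iii) to a larger weight. From now on, $K$ denotes constants which depend only on $g$, $a$ and $\xi_0$. The parameters will be fixed in the following order: first $\mathcal V$ and $L$, then a threshold $\theta$, then $\eta$ (hence $w$), and last $\delta$, which is always assumed small enough.

Set $\nu:=\beta/4$ and fix an integer $\ell$ with $\beta(1+\beta)^{\ell-1}\geq e^{2\nu\ell}$. Define
$$
\Lambda(\xi):=\nu+\frac1\ell\log\bigl\|P_\ell(\phi_{-\ell/2}\xi)\bigr\|,\qquad\Lambda_t(\xi):=\Bigl|\int_0^t\Lambda(\phi_s\xi)\,ds\Bigr|.
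$$
Since $P_t$ is symplectic, $\|d\phi_t\|=\|P_t\|=\|P_t^{-1}\|\geq1$. Thus $\Lambda$ is even and Lipschitz, and $\nu\leq\Lambda\leq C$.

\begin{lemma}\label{LEMshoot}
For all $\xi\in U^gM$ and $t\in\R$,
\begin{equation}\label{growth}
\|d\phi_t(\xi)\|\leq Ke^{\Lambda_t(\xi)-\nu|t|}.
\end{equation}
Moreover, every nonzero $Y_0\in E_\xi$ is the initial value of an $a$-admissible field along the geodesic of $\xi$ such that
$$
K^{-1}|Y_0|\leq e^{-\Lambda_t(\xi)}|Y(t)|\leq K|Y_0|\qquad\forall t\geq0.
$$
\end{lemma}

\begin{proof}
It is enough to prove (\ref{growth}) for $t\geq\ell$. Given $u\in[0,\ell)$, consider the blocks $[u+j\ell,u+(j+1)\ell]$ contained in $[0,t]$, and let $S(u)$ be the sum of the corresponding numbers $\log\|P_\ell\|$. The mean value of $S$ is $\Lambda_t(\xi)-\nu t+O(\ell)$, and $\log\|P_t\|\leq S(u)+C\ell$ for every $u$. This gives (\ref{growth}).

Now choose $u$ such that $S(u)$ is at least the mean value. At the start of each block, apply ($*$) with $Z$ of norm $\beta|Y|$ in the direction most expanded by $P_\ell$. For one of the two signs of $Z$ we have $|P_\ell(Y+Z)|\geq\beta\|P_\ell\||Y|$. In the other $\ell-1$ steps, apply ($*$) with $Z=\beta Y$. Over the block, $|Y|$ is multiplied by at least $e^{2\nu\ell}\|P_\ell\|$. Using Jacobi fields outside the blocks, we obtain $|Y(t)|\geq K^{-1}e^{\Lambda_t(\xi)+\nu t}|Y(0)|$.

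Therefore, for a fixed large $t$, any initial vector can be made to grow by at least $e^{\Lambda_t}$, while its Jacobi field grows by at most $e^{\Lambda_t}$. On successive intervals of this length, we use the first option if $e^{-\Lambda_s(\xi)}|Y(s)|\leq|Y_0|$ at the starting time $s$, and the second one otherwise.
\end{proof}

The new weight is
$$
q(\xi):=\sup_{u\in\R}\,w(\phi_u\xi)\,e^{-\Lambda_u(\xi)},\qquad\rho(t):=\sigma q(\dot\gamma(t)).
$$
The function $q$ is even and $w\leq q\leq1$. It is Lipschitz, because by (\ref{growth}) the term of index $u$ has Lipschitz constant $O((1+|u|)e^{-\nu|u|})$. The constant $\mathrm{Lip}(q)$ depends on $w$, but $\sigma\mathrm{Lip}(q)$ is as small as we wish.

By definition $q(\phi_t\xi)\leq e^{\Lambda_t(\xi)}q(\xi)$ for all $t$. Since $|\kappa|\leq\eta\rho$, it follows that $|\rho'|\leq C\rho$. As $\rho>0$ at the visits, $\rho$ is positive everywhere. We shall also use the following consequence of the definition.
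\begin{itemize}
\item[(V)] On an interval where $w(\dot\gamma)=0$, the curve $\gamma$ is a geodesic. There is a time $t_*$, possibly an endpoint, such that $(\log\rho)'=-\Lambda(\dot\gamma)$ before $t_*$ and $(\log\rho)'=\Lambda(\dot\gamma)$ after $t_*$.
\end{itemize}

\begin{lemma}\label{LEMcount}
Assume $\eta\leq1/K$. If $q(\xi)>0$ and $R>0$, the set of $t$ with $d(\dot\gamma(t),\xi)\leq R\sigma q(\xi)$ is covered by $\lceil(KR)^\alpha\rceil$ unit intervals.
\end{lemma}

\begin{proof}
Since $T\leq\delta\sigma^{-\alpha}$, we may assume that $R\sigma$ is smaller than any given constant depending on $q$. The supremum defining $q(\xi)$ is attained at some $u$, say $u\geq0$. Then $q(\phi_s\xi)=e^{\Lambda_s(\xi)}q(\xi)$ on $[0,u]$, and $q(\phi_u\xi)=w(\phi_u\xi)$. For $t$ as in the statement, set
$$
h(s):=\frac{d(\dot\gamma(t+s),\phi_s\xi)}{\sigma q(\phi_s\xi)}.
$$
Let $K_0$ be the constant in (\ref{growth}), and fix $\ell_1$ with $K_0e^{-\nu\ell_1}\leq1/4$. As long as $\sigma h(s)$ is small, we have $\rho(t+s)\leq2\sigma q(\phi_s\xi)$. Then (\ref{growth}), the bound $|\kappa|\leq\eta\rho$ and Gronwall's Lemma give
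$$
h(s+s')\leq2K_0e^{-\nu s'}h(s)+K\eta\qquad\mbox{for }0\leq s'\leq\min\{\ell_1,u-s\}.
$$
By induction over steps of length $\ell_1$, we get $h\leq K(R+\eta)$ on $[0,u]$. So the translate by $u$ of our set is contained in the set of Lemma \ref{LEMcurve} (iii), taken at $\phi_u\xi$ with $K(R+\eta)$ in place of $R$. If $R$ and $\eta$ are both at most $c/K$, one interval suffices. For larger $R$, we use $R+\eta\leq2R$.
\end{proof}

\subsection{Dealing with the opposite strand}

By Lemma \ref{LEMcount}, no other strand of $\dot\gamma$ comes within $\rho(t)/K$ of $\dot\gamma(t)$, and at most one comes that close to $-\dot\gamma(t)$. This opposite strand may however be extremely close. We first solve the linearized problem of moving it away.

Let $\ell_0\geq4$ be at least the steering time of $\xi_0$. Extending by Jacobi fields, we can steer along $\phi_{[-\ell_0,\ell_0]}\xi_0$, in either direction of time. In parallel frames, an $a$-admissible field remains $2a$-admissible if the curvature operator changes by less than $a$. We can therefore fix $\mathcal V$ so small that the following holds.
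\begin{itemize}
\item[(M)] For every visit $p$, any nonzero value of $Y$ at $p-\ell_0$ can be joined to a positive multiple of any nonzero value at $p+\ell_0$ by a $2a$-admissible field along $\gamma$.
\end{itemize}

\begin{lemma}\label{LEMwiden}
There are $L$ and $K$, depending only on $g,a,\xi_0$, such that the following holds whenever $\eta\leq\theta/K$. Let $y$ be a normal field along $\gamma|_{[t_-,t_+]}$ such that $|\J y|\leq C\eta\rho$ and $|Y|\leq\theta\rho$, with $|Y|=\theta\rho$ at $t_\pm$. Then there is a $Ca$-admissible field $\tilde y$ with $\tilde Y(t_\pm)=Y(t_\pm)$ and
$$
\theta\rho/K\leq|\tilde Y|\leq K\theta\rho.
$$
If $t_+-t_-\leq L$, one can take $\tilde y=y$.
\end{lemma}

\begin{proof}
Call $|Y|/(\theta\rho)$ the relative size. If $\eta/\theta$ is small enough, then $y$ is $a$-admissible wherever its relative size exceeds a given positive constant. By Gronwall's Lemma, the relative size is bounded below within any given distance of $t_\pm$, again if $\eta/\theta$ is small enough. This will settle the case $t_+-t_-\leq L$ once $L$ is chosen. So assume $t_+-t_->L$. The constants $K$ below do not depend on $L$.

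Let $p_1<\cdots<p_k$ be the visits in $[t_-+\ell_0,t_+-\ell_0]$. Removing the intervals $(p_i-\ell_0,p_i+\ell_0)$ leaves intervals $I_0,\ldots,I_k$. Property (V) applies to the part of each $I_i$ which lies at distance at least $2\ell_0$ from $t_\pm$. If that part is empty, we keep $y$ on $I_i$. Otherwise let $t_*$ be given by (V).

For two times $t_0\leq t\leq t_*$ in that part, (\ref{growth}) and (V) give
$$
\|P_{t_0-t}(\dot\gamma(t))\|\leq Ke^{-\nu(t-t_0)}\rho(t_0)/\rho(t).
$$
By variation of constants,
\begin{equation}\label{slope}
\frac{|Y(t_0)|}{\rho(t_0)}\leq K\,\frac{|Y(t)|}{\rho(t)}+K\eta.
\end{equation}
Hence the relative size of $y$ is at least $1/K$ on $I_0$ up to $t_*$. Symmetrically, it is at least $1/K$ on $I_k$ from $t_*$ on. If $k=0$, we take $\tilde y=y$.

Let $k\geq1$. On $I_0$ we keep $y$ up to $t_*$ and continue it by Lemma \ref{LEMshoot}. On $I_k$ we do the same backward in time. On each other $I_i$, we choose a vector of relative size $1$ at $t_*$ and apply Lemma \ref{LEMshoot} in both directions. By (V), all these fields have relative size in $[1/K,K]$.

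Around each $p_i$, property (M) joins the field on $I_{i-1}$ to $\lambda_i$ times the field on $I_i$, and necessarily $\lambda_i\in[1/K,K]$. It remains to absorb these factors. If $|h'|,|h''|\leq\beta$, multiplication by $e^h$ turns an $a$-admissible field into a $Ca$-admissible one. So for $L$ large, we can pass between two constant multiples of a field, with ratio $\lambda_i$, within an interval of length $L/3$.

Such intervals are available in $I_0\cup\cdots\cup I_k$, one next to each $[p_i-\ell_0,p_i+\ell_0]$, without overlaps. Indeed, if $k=1$, one of $I_0,I_1$ has length at least $L/2-\ell_0$. If $k\geq2$, each of $I_1,\ldots,I_{k-1}$ has length at least $L-2\ell_0$. When the chosen interval lies before $p_i$, we also divide the field given by (M) by $\lambda_i$. The pieces now fit together.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP}]
Step 1: Pairs of opposite strands. Consider a graph $t\mapsto\exp_{\gamma(t)}y(t)$ with $|Y|$ small, and let $\kappa^*$ be its curvature. Since $|\kappa|,|\kappa'|\leq1$, expanding the curvature in Fermi coordinates along $\gamma$ gives
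\begin{equation}\label{fermi}
|\kappa^*|\leq C\bigl(|\J y|+|\kappa|+|Y|^2\bigr),\qquad|\J y|\leq C\bigl(|\kappa^*|+|\kappa|+|Y|^2\bigr).
\end{equation}
When $\kappa^*$ is bounded, the distance from the unit tangent of either curve at $t$ to the nearby unit tangents of the other lies between $c|Y(t)|$ and $C|Y(t)|$.

We say that $t$ is {\it $\theta$-linked} to $t'$ if the curve $\gamma$ near $t'$, run backward, is such a graph, with $\gamma(t')$ lying over $\gamma(t)$ and $|Y(t)|<\theta\rho(t)$. In that case $\rho(t')/\rho(t)$ is close to $1$. By Lemma \ref{LEMcount}, there is $\theta_0=c/K$ such that, for $\theta_0$-linked times, each of $t,t'$ determines the other. The map $t\mapsto t'$ is defined on an open set, has derivative close to $-1$, and has no fixed point. A circle map of negative degree has a fixed point, so some time is not $\theta_0$-linked to any time. We take it as the origin and order the other times in $(0,T)$.

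Let $K$ be large enough for Lemmas \ref{LEMcount} and \ref{LEMwiden}. Fix $\theta$ so that $K\theta/\theta_0$ is smaller than a suitable $c$, and then fix $\eta\leq\min\{a,1\}\,\theta/K$. The origin is not a member of any $CK\theta$-linked pair, so the order of the two times is constant along a continuous family of such pairs.

Let $\mathcal D$ be the open set of $t\in(0,T)$ which are $\theta$-linked to some $t'>t$, and let $\mathcal D'$ be its image under $t\mapsto t'$. These two sets are disjoint. Otherwise we would have $t<t'<t''$ with both $\dot\gamma(t)$ and $\dot\gamma(t'')$ within $C\theta\rho(t')$ of $-\dot\gamma(t')$. By Lemma \ref{LEMcount}, $t$ and $t''$ would lie in one unit interval, hence at distance at most $C\theta\rho(t')$ from each other. But the short arc between them can contain neither $t'$ nor the origin.\\

\noindent Step 2: The new curve. By (\ref{fermi}), Lemma \ref{LEMwiden} applies on each component of $\mathcal D$. On the corresponding component of $\mathcal D'$, we replace the graph of $y$ by the graph of $\tilde y$. Only the finitely many components longer than $L$ are affected. We obtain a closed curve $\hat\gamma$ whose unit tangents differ from those of $\gamma$ by at most $CK\theta\rho\leq\delta$. After reversing it if necessary, one of its tangents is within $\delta$ of $\mathcal U$. Its speed in the old parameter is close to $1$, so we may check (S1)--(S4) in that parameter. Define $r$ by
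$$
\frac{r(t)}{\rho(t)}=\frac{r(t')}{\rho(t')}:=\frac{|\tilde Y(t)|}{\rho(t)}\quad\mbox{for }t\in\mathcal D,\qquad r:=\theta\rho\quad\mbox{outside }\mathcal D\cup\mathcal D'.
$$
Then $\theta\rho/K\leq r\leq K\theta\rho\leq\delta$. The function $\log r$ is $C$-Lipschitz, which gives (S1). Property (S2) follows from $\eta\rho\leq ar$, from (\ref{fermi}) and from the admissibility of $\tilde y$.

Write $\hat\Delta$ and $\Delta$ for the functions attached to $\hat\gamma$ and $\gamma$. Suppose that $\hat\Delta(t,s)\leq R\max\{r(t),r(s)\}$ with $R\geq1$. Then $\Delta(t,s)\leq CRK\theta\max\{\rho(t),\rho(s)\}$. If $R\sigma\mathrm{Lip}(q)\leq1$, this implies $\rho(s)\leq2\rho(t)$, hence
\begin{equation}\label{old}
\Delta(t,s)\leq CRK\theta\rho(t)\leq R\rho(t)/K.
\end{equation}
Lemma \ref{LEMcount}, applied at $\pm\dot\gamma(t)$, now gives (S4) with a constant depending only on $g$. If $R\sigma\mathrm{Lip}(q)>1$, then $T\leq\delta\sigma^{-\alpha}\leq R^\alpha$ and (S4) is trivial.

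Finally, suppose that $\hat\Delta(t,s)\leq r(t)$ and $|t-s|\geq3/2$. By (\ref{old}) with $R=1$ and Lemma \ref{LEMcount}, the two strands are opposite. The earlier one has not been modified, since it has only one close opposite strand. The later one is the graph over it of $\tilde y$, extended by $y$ outside $\mathcal D$. At the point corresponding to $t$ we have $|\tilde Y|\geq r(t)/2$, by the definitions of $r$ and $\mathcal D$. Hence $\hat\Delta(t,s)\geq c\,r(t)$, which is (S3).
\end{proof}

\section{Proof of Theorem \ref{THM}}\label{Sproof}

The curves of Proposition \ref{PROP} are turned into geodesics by the following lemma, proved in Appendix \ref{Aconf}.

\begin{lemma}\label{LEMconf}
Let $\gamma$ and $r$ satisfy (S1)--(S4), with $a\leq a_0$ and $r\leq\delta\leq c$. Then there is a smooth function $f$ with $\|f\|_{C^1}\leq C\delta$ and $\|f\|_{C^2}\leq Ca$, such that $e^fg$ has a closed geodesic on which $f$ vanishes and which is, up to reparametrization, $C\delta$-close to $\gamma$ in $C^1$.
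\end{lemma}

Let $\mathcal U$ be the open ball of radius $\epsilon/2$ around $(x,v)$. If it contains a periodic vector, we take $f=0$. So assume that it does not. By Lemma \ref{LEMsteer} (i), we can apply Proposition \ref{PROP} and Lemma \ref{LEMconf} with $a=a_0$ and $\delta$ small. This proves the first assertion.

To get $\|f\|_{C^2}<\epsilon$, fix $a\leq a_0$ with $Ca<\epsilon$. It suffices to find a recurrent $a$-steerable vector in $\mathcal U$. Suppose there is none. By Lemma \ref{LEMsteer} (ii), a dense subset of $\mathcal U$ is $(A,\lambda)$-dominated, with fixed $A$ and $\lambda$. This condition is closed and invariant, so it holds on the compact invariant set
$$
\mathcal K:=\overline{\textstyle\bigcup_t\phi_t(\mathcal U)}.
$$
In case (b), this is a contradiction.

In case (a), $E^+$ and $E^-$ are lines. A dominated splitting with given dimensions is unique and continuous, so their angle is bounded below on $\mathcal K$. Since $P_t$ preserves area, the product $\|P_t|_{E^+}\|\,\|P_t|_{E^-}\|$ is bounded above and below. With (\ref{dom}), this shows that $\mathcal K$ is a hyperbolic set. By the Anosov Closing Lemma (see \cite{fh}), every recurrent point of a compact hyperbolic set is a limit of periodic points of the flow. So $\mathcal U$ contains a periodic vector, again a contradiction. Theorem \ref{THM} is proved.

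\begin{proof}[Proof of Corollary \ref{COR}]
Let $f$ be given by Theorem \ref{THM}, and let $(\tilde x,\tilde v)$ be the periodic vector near $(x,v)$. By interpolation, $\|f\|_{C^{1,s}}\leq C\epsilon^{1-s}C_g^s$. There is a smooth diffeomorphism $\Phi$ of $M$, $C\epsilon$-close to the identity in $C^3$, whose differential sends $(x,v)$ to $(\tilde x,\tilde v)$. The metrics $\Phi^*(e^fg)$ have the required property and converge to $g$ as $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CORgeneric}]
Identify all unit tangent bundles with the bundle of tangent half-lines, and fix a countable basis $(\mathcal U_j)$ of nonempty open sets. The set of $C^2$ metrics having a nondegenerate periodic orbit through $\mathcal U_j$ is open. To see that it is dense, approximate by a smooth metric and apply Theorem \ref{THM} (a). Then use the theorem of Klingenberg and Takens \cite{kt}, by which a closed geodesic can be made nondegenerate by a $C^\infty$-small perturbation which keeps it a geodesic. We conclude by intersecting over $j$.
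\end{proof}

\appendix

\section{Proof of Lemmas \ref{LEMsteer}, \ref{LEMloop}, \ref{LEMpugh} and \ref{LEMconf}}

\subsection{Proof of Lemma \ref{LEMsteer}}\label{Asteer}

For (i), we work in a parallel frame on $[0,1]$. Given unit vectors $Y_0,Y_1\in\R^D$, choose a smooth $y$ with these end data. Add to it $\chi(t)(b_0+tb_1)$, where $\chi$ vanishes near the ends and equals $1$ near the zeros of $Y$. For all small $(b_0,b_1)$ outside a smooth curve in $\R^D$, the new $Y$ has no zero. Small modifications of this field serve for nearby end data. By compactness, $|y''|/|Y|$ can be bounded uniformly, and (i) follows.

For (ii), let $\xi$ be recurrent, and set $|u|_j:=|P_ju|$ for $u\in E_\xi$. A {\it chain} is a sequence of nonzero vectors with $|u_{j+1}-u_j|_j<\beta|u_j|_j$. By ($*$), each chain gives an $a$-admissible field with $Y(j)=P_ju_j$.\\

\noindent Step 1: Assume that no chain starting from $u$ at time $k$ ever reaches the line $\R v$. We claim that
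\begin{equation}\label{twolines}
\frac{|v|_{j}}{|v|_k}\leq A\lambda^{j-k}\frac{|u|_{j}}{|u|_k}\qquad\forall j\geq k,
\end{equation}
where $A$ and $\lambda<1$ depend only on $\beta$. Normalize $|u|_k=|v|_k=1$. Suppose that $u_j=u+s_jv$, with $s_j>0$, can be reached at time $j$. The vector $u$ can be reached too, and both have the same distance $h_j$ to $\R v$ for the norm $|\cdot|_j$. Our assumption gives
$$
\beta\max\{|u|_j,|u_j|_j\}\leq h_j\leq\min\{|u|_j,|u_j|_j\}.
$$
Hence $s_j|v|_j\leq(2/\beta)\min\{|u|_j,|u_j|_j\}$, and the chain can be continued with $s_{j+1}=(1+\beta^2/3)s_j$. Starting from $s_{k+1}=\beta/2$, the bound $s_j|v|_j\leq(2/\beta)|u|_j$ yields (\ref{twolines}).\\

\noindent Step 2: Fix $u$ and $k$. The sets of lines reached from $(u,k)$ at times $j>k$ are open and increase with $j$. Suppose that some line is never reached, and let $F$ be the union of all such lines. If $v\in F$ and $u'\notin F$, Step 1 gives $|v|_j/|u'|_j\to0$. So the sum of two vectors of $F$ lies in $F$, and $F$ is a subspace. It is proper, since $u\notin F$.

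Let $G$ be a complement of $F$. By compactness, all lines of $G$ are reached by some time. So (\ref{twolines}) holds for all nonzero vectors of $G$ and $F$, and all large starting times. Take limits of $P_jG$ and $P_jF$ along a sequence with $\phi_j\xi\to\xi$. The limits have complementary dimensions and satisfy (\ref{dom}), with $A$ replaced by $CA$. That inequality forces their intersection to be zero. Thus $\xi$ is $(CA,\lambda)$-dominated.\\

\noindent Step 3: Otherwise, from every $(u,k)$ all lines are reached at some common time. The half-lines reached at that time form an open subset $O$ of the sphere, and $O\cup-O$ is the whole sphere. By connectedness, $O$ contains two opposite half-lines. Starting again from these, we reach every half-line at some later time. All vectors near $u$ can be sent to $u$ in one step, so by compactness this time can be chosen independently of the initial vector. Hence $\xi$ is $a$-steerable.

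\subsection{Proof of Lemma \ref{LEMloop}}\label{Aloop}

In this proof, constants may depend on $\psi$ and $Q$.\\

\noindent Step 1: Discretization. The first return map to $Q$ is, almost everywhere, a measure preserving bijection, and the return time has finite integral. Divide $Q$ into $m^D$ equal cells, indexed by $V:=\{1,\ldots,m\}^D$. The proportions in which cells are sent to cells form a doubly stochastic matrix. For each positive entry, choose an orbit segment between the two cells whose duration is at most the average duration for that entry.

By the Birkhoff--von Neumann theorem, the matrix is a convex combination of permutation matrices. For one of these permutations, the chosen segments have total duration at most $Cm^D$. On each of its segments, of duration $\tau$ say, insert $\lceil\tau\rceil-1$ auxiliary points. We obtain a permutation $\pi$ of a set $W\supset V$, with $|W|\leq C_0m^D$.

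For $e\in\Z^D$, an {\it edge of type $e$} goes from $v$ to $\pi v+e$. When $e\neq0$, we require that $\pi v$ and $\pi v+e$ belong to $V$. The edges of a given type form a partial injection. Set
$$
J:=\bigl\lceil\tfrac14\log_4m\bigr\rceil,\qquad\vartheta_j:=4^jm^{-1+1/(50D)},\qquad H_j:=\bigl\lceil2\vartheta_j^{-1}\log|W|\bigr\rceil,
$$
and let $\mathcal G_j$ be the directed graph on $W$ formed by the edges with $|e|_\infty\leq4^j$. A directed cycle of length at most $2H_j$ in $\mathcal G_j$, with $0\leq j<J$, gives data $x_i,y_i,\tau_i$ such that
$$
\Bigl(\sum_i\tau_i\Bigr)\max_i|x_i-y_i|^\alpha\leq CH_j(4^j/m)^\alpha\leq Cm^{-1/(100D)}\log m.
$$
So we assume that no such cycle exists, and we derive a contradiction for large $m$.\\

\noindent Step 2: Splitting a set. Let $j<J$ and let $S\subset W$ have at least four elements. We claim that $S=S'\sqcup S''$, where both parts have at most $\frac78|S|$ elements and, for each type in $\mathcal G_j$, at most $\vartheta_j|S|$ edges go from $S'$ to $S''$.

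We work in the graph induced on $S$. The forward and backward balls of radius $H_j$ around a vertex meet only at that vertex. So one of them has at most $(|S|+1)/2$ elements. Suppose that this is the forward ball for at least half of the vertices; the other case is symmetric.

Start with $S'=\emptyset$. While $|S'|<|S|/4$, choose such a vertex outside $S'$, and consider its forward balls $B_k$ in the graph induced on $S\setminus S'$. Since $(1+\vartheta_j)^{H_j}>|W|$, some $k<H_j$ satisfies $|B_{k+1}|\leq(1+\vartheta_j)|B_k|$. Add $B_k$ to $S'$. At the end, $|S|/4\leq|S'|\leq\frac78|S|$, and at most $\vartheta_j|S'|$ vertices of $S\setminus S'$ receive an edge from $S'$. This proves the claim.\\

\noindent Step 3: Iteration. Let $\mathcal P_0:=\{W\}$, and obtain $\mathcal P_{j+1}$ by splitting in this way all the pieces of $\mathcal P_j$ with at least four elements. Let $l_j$ be the number of $v$ such that $\mathcal P_j$ separates $v$ from $\pi v$. For an integer $s$, let $b_j(s)$ be the maximum over $|e|_\infty\leq s$ of the number of pairs $(v,v+e)$ in $V$ separated by $\mathcal P_j$. Dividing $e$ into $k$ steps which are monotone in each coordinate, we see that
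\begin{equation}\label{subadd}
b_j(ks)\leq k\,b_j(s).
\end{equation}
We claim that
\begin{equation}\label{induction}
l_j\leq\vartheta_j|W|,\qquad b_j(4^j)\leq6j\vartheta_j|W|.
\end{equation}
Consider a piece $S=S'\sqcup S''$ of $\mathcal P_j$, and set $l_S:=|\pi S\setminus S|$. The sum of the $l_S$ is at most $l_j$. Since $\pi$ is a bijection,
$$
|S'\setminus\pi S'|=|\pi S'\setminus S'|\leq l_S+\vartheta_j|S|.
$$
So the splitting separates at most $l_S+2\vartheta_j|S|$ new pairs $(v,\pi v)$. Therefore $l_{j+1}\leq2l_j+2\vartheta_j|W|\leq\vartheta_{j+1}|W|$.

Next, let $v\in S'\cap V$ and $v+e\in S''\cap V$, with $|e|_\infty\leq4^j$. Either $v\notin\pi S'$, or the edge of type $e$ issued from $\pi^{-1}v$ goes from $S'$ to $S''$. So there are at most $l_S+2\vartheta_j|S|$ such $v$. Counting $-e$ as well, we get $b_{j+1}(4^j)\leq b_j(4^j)+6\vartheta_j|W|$. With (\ref{subadd}), this proves (\ref{induction}).\\

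\noindent Step 4: Conclusion. Let $k:=\lfloor(24C_0J\vartheta_J)^{-1}\rfloor$ and $s:=4^Jk$. For large $m$, the number $s$ is comparable to $m^{1-1/(50D)}/\log m$, and $b_J(s)\leq m^D/4$ by (\ref{subadd}) and (\ref{induction}). So for each $e\in\{0,\ldots,s\}^D$, at least half of the points $v\in V$ lie in the same piece as $v+e$. Averaging over $e$, we find a piece of $\mathcal P_J$ with at least
$$
s^D/2\geq c\,m^{D-1/50}(\log m)^{-D}
$$
elements. But every piece has at most $\max\{3,(7/8)^J|W|\}\leq Cm^{D-1/42}$ elements. This is the desired contradiction.

\subsection{Proof of Lemma \ref{LEMpugh}}\label{Apugh}

Set $G_k:=(F_k^*F_k)^{-1}$. The function $\log\det\bigl(\sum_ke^{u_k}G_k\bigr)$ is at least $D\max_ku_k$ minus a constant. So it attains its minimum on the hyperplane $\sum_ku_k=0$. At a minimum point, set $a_k:=e^{u_k}$ and $G:=\sum_ka_kG_k$. By Lagrange's rule, the numbers $\mathrm{tr}(a_kG^{-1}G_k)$ are all equal. Their sum is $D$, hence $a_kG_k\leq(D/N)G$.

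Define $\|z\|^2:=\langle G^{-1}z,z\rangle$, $A_k:=a_kG_kG^{-1}$ and $m_k^2:=a_kN/D$. The $A_k$ are self-adjoint and positive for this norm, and their sum is the identity. Moreover,
$$
|F_kz|^2=\langle G_k^{-1}z,z\rangle\geq m_k^2\|z\|^2
$$
and
$$
|F_kA_kz|^2=a_k^2\langle G_kG^{-1}z,G^{-1}z\rangle\leq a_k\frac DN\|z\|^2=\Bigl(\frac DN\Bigr)^2m_k^2\|z\|^2.
$$

\subsection{Proof of Lemma \ref{LEMconf}}\label{Aconf}

We write $d_g$ for the distance in $M$. In normal coordinates $(x,z)\in\R\times\R^{n-1}$, a graph $z=u(x)$ of bounded slope is a geodesic if and only if $u''=\Gamma(x,u,u')$, for a smooth map $\Gamma$. In general, its curvature is the image of $u''-\Gamma(x,u,u')$ under a linear isomorphism which depends smoothly on $(x,u,u')$. All bounds on these maps are uniform in the choice of coordinates.\\

\noindent Step 1: Crossings take little time. Let $I$ be an interval of length at most $\tau_0$, where $\tau_0=\tau_0(g)$ is small. For small $\mu>0$, let $X_\mu$ be the set of $t\in I$ for which some $t'$ satisfies
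$$
|t-t'|\geq3\quad\mbox{and}\quad d_g(\gamma(t),\gamma(t'))\leq\mu\max\{r(t),r(t')\}.
$$
We claim that $X_\mu$ has measure at most $C_*\mu$, with $C_*=C_*(g)$.

Divide the circle into intervals $I'$ of length between $\tau_0/2$ and $\tau_0$, and keep those at distance at least $2$ from $I$. Set $r_{I'}:=\max_{I\cup I'}r$ and $\Delta_{I'}:=\min_{I\times I'}\Delta$. By (S1) and (S3), $\Delta_{I'}\geq c\,r_{I'}$.

Suppose that $\gamma(I)$ and $\gamma(I')$ come within $\mu r_{I'}$ of each other at some point. Take normal coordinates there, with the first axis bisecting the smaller angle between the two tangent lines. Both arcs, slightly extended, are graphs. Their difference $e$ satisfies
$$
|e(0)|\leq C\mu r_{I'},\qquad|e'(0)|\geq c\Delta_{I'},\qquad|e''|\leq C\bigl(|e|+|e'|+r_{I'}\bigr),
$$
the last bound coming from (S2). Hence $|e''|\leq C|e'(0)|$, and $|e(x)|\geq c\Delta_{I'}|x|-C\mu r_{I'}$ for $|x|\leq2\tau_0$. So $I'$ contributes at most $C\mu r_{I'}/\Delta_{I'}$ to the measure of $X_\mu$.

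Fix $t_0\in I$ and $R\geq1$. If $\Delta_{I'}\leq Rr_{I'}$, then (S1), (S2) and Gronwall's Lemma give a time $t'$ within $\tau_0$ of $I'$ such that $\Delta(t_0,t')\leq CR\max\{r(t_0),r(t')\}$. By (S4), there are at most $CR^\alpha$ such intervals $I'$. Since $\alpha<1$,
$$
\sum_{I'}\frac{r_{I'}}{\Delta_{I'}}\leq C\sum_{k\geq0}2^{k(\alpha-1)}\leq C,
$$
and the claim follows.\\

\noindent Step 2: Moving the curvature away from the crossings. Let $\tau\leq\tau_0$ be a small constant, and set $\mu:=\tau/(100C_*)$. In this step, $C$ does not depend on $\tau$. Divide the circle into intervals $I_i$ of length between $\tau/2$ and $\tau$, and set
$$
r_i:=\min_{I_i}r,\qquad h_i:=\mu r_i/100.
$$
In normal coordinates tangent to $\gamma$ at the start of $I_i$, the arc $\gamma(I_i)$ is the graph of a function $u_0$ on an interval $[0,\tau_i]$. Consider the abscissae in $[\tau_i/10,9\tau_i/10]$ of the points $\gamma(t)$ with $t\in I_i\setminus X_\mu$. Mollifying the indicator function of this set at scale $h_i$, we obtain a smooth function $\chi$ with
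$$
0\leq\chi\leq1,\qquad\int\chi\geq\tau_i/2,\qquad|\chi^{(k)}|\leq Ch_i^{-k}\quad(k\leq2).
$$
For a bounded function $F$ on $[0,\tau_i]$, let $\Pi F$ be the affine function such that $F-\chi\Pi F$ is orthogonal to $1$ and $x$. The Gram matrix of $1$ and $x/\tau_i$ for the measure $\chi\,dx/\tau_i$ is uniformly positive definite, so $\|\Pi F\|_\infty\leq C\|F\|_\infty$. We solve
$$
e''=F_e-\chi\Pi F_e,\quad e(0)=e'(0)=0,\quad\mbox{where}\quad F_e:=\Gamma(x,u_0+e,u_0'+e')-u_0''.
$$
By (S1) and (S2), $\|F_0\|_\infty\leq Car_i$. For small $\tau$, the integrated equation is a contraction of the unit ball of $C^1$, and its solution satisfies
$$
\|F_e\|_\infty\leq Car_i,\qquad|e'|\leq C\tau ar_i,\qquad|e|\leq C\tau^2ar_i.
$$
Since $h_i$ is proportional to $\tau r_i$, we can fix $\tau=\tau(g)$ so that $|e|\leq h_i$.

The orthogonality conditions give $e(\tau_i)=e'(\tau_i)=0$. The function $u:=u_0+e$ solves
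$$
u''=\Gamma(x,u,u')-\chi\Pi F_e.
$$
So it is smooth, and its graph is a geodesic of $g$ near both ends. These graphs therefore form a smooth closed curve $\tilde\gamma$, which is $C\delta$-close to $\gamma$ in $C^1$.\\

\noindent Step 3: The conformal factor. A curve is a reparametrized geodesic of $e^fg$ exactly when the normal component of the $g$-gradient of $f$ equals $2\kappa$. Let $\zeta$ be a smooth function on $\R^{n-1}$, equal to $1$ near $0$ and supported in the unit ball. In the coordinates of Step 2, set
$$
f_i(x,z):=\bigl\langle W(x),z-u(x)\bigr\rangle\,\zeta\Bigl(\frac{z-u(x)}{h_i}\Bigr).
$$
This function vanishes on the graph of $u$. Its gradient there is normal, and is the image of $W$ under a linear isomorphism. So the geodesic condition holds for $W=H(x,u,u')\,\chi\Pi F_e$, where $H$ is a smooth matrix determined by the metric. The functions $u',u'',u'''$ are bounded by $C$, so $|W^{(k)}|\leq Car_ih_i^{-k}$ for $k\leq2$. Consequently
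$$
\|f_i\|_{C^1}\leq Car_i\leq C\delta,\qquad\|f_i\|_{C^2}\leq Car_i/h_i\leq Ca.
$$

It remains to see that these functions do not interfere. Every point of the support of $f_i$ is within $10h_i$ of some $\gamma(t)$, where $t\in I_i\setminus X_\mu$ is at distance at least $\tau/100$ from the ends of $I_i$. The support of $f_j$ and the $j$-th arc of $\tilde\gamma$ lie within $10h_j$ of $\gamma(I_j)$. If one of them meets the support of $f_i$, then for such a $t$ and some $t'\in I_j$,
$$
d_g(\gamma(t),\gamma(t'))\leq20\max\{h_i,h_j\}\leq\mu\max\{r(t),r(t')\}.
$$
Since $t\notin X_\mu$, we have $|t-t'|<3$. As $\gamma$ has small curvature and the injectivity radius exceeds $10$, this gives $|t-t'|\leq C\delta<\tau/100$, so $j=i$.

Thus the supports are pairwise disjoint, and each of them meets $\tilde\gamma$ only along its own arc. The function $f:=\sum_if_i$ has all the required properties.

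\end{document}
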